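\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[top=3.5cm, bottom=3.5cm, left=3cm, right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Cohomology and perturbations of simple $C^*$-algebras]{On Hochschild cohomology and perturbations of simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05, 46M20; Secondary 46L57, 46H25}
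\keywords{Hochschild cohomology, simple $C^*$-algebras, perturbation of multiplication, similarity, infinite tensor products}

\begin{document}

\begin{abstract}
We prove that the bounded Hochschild cohomology group $H^2(A,A)$ vanishes for every simple unital $C^*$-algebra $A$. This extends Sakai's theorem on derivations to degree two, and it appears to be new already for the CAR algebra. We also prove the nonlinear counterpart: every associative product on $A$ close to the original one is isomorphic to it through a map close to the identity. Both results rest on a variational principle reminiscent of the accumulation of distortion in infinite tensor products. For nuclear algebras only classical results are used, while the general case relies on the recently announced solution of Kadison's similarity problem. An example built from tensor products of matrix algebras shows that the vanishing theorem fails without simplicity.
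\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Sakai \cite{Sakai}, every derivation of a simple unital $C^*$-algebra is inner. The corresponding fact for von Neumann algebras became the first case of an extensive cohomology theory, in which cocycles are trivialized by averaging and passing to weak$^*$ limits. For $C^*$-algebras such limits leave the algebra, and much less is known beyond degree one. Degree two is of particular interest because it governs small perturbations of the product.

Let $A$ be a Banach algebra and $X$ a Banach $A$-bimodule. We write $C^n(A,X)$ for the space of bounded $n$-linear maps from $A$ to $X$, with $C^0(A,X)=X$. In low degrees the Hochschild coboundary is given by
\begin{align*}
\partial u(a)&=au-ua,\\
\partial L(a,b)&=aL(b)-L(ab)+L(a)b,\\
\partial\omega(a,b,c)&=a\omega(b,c)-\omega(ab,c)+\omega(a,bc)-\omega(a,b)c,
\end{align*}
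and $H^n(A,X)$ is the cohomology of this complex. Sakai's theorem says that $H^1(A,A)=0$ for simple unital $C^*$-algebras.

Let $m_0$ be the product of $A$. We call $A$ \emph{strongly stable} if every associative $m\in C^2(A,A)$ sufficiently close to $m_0$ admits an algebra isomorphism $(A,m)\to(A,m_0)$ whose distance from the identity tends to zero with $\|m-m_0\|$. Johnson \cite{Johnson77} and Raeburn and Taylor \cite{RT} proved that
\[
H^2(A,A)=H^3(A,A)=0\quad\Longrightarrow\quad A\text{ is strongly stable}.
\]
These results lead to two questions.
\begin{enumerate}
\item[(Q1)] Is $H^2(A,A)=0$ for every simple unital $C^*$-algebra $A$?
\item[(Q2)] Is every simple unital $C^*$-algebra strongly stable?
\end{enumerate}
As far as we know, neither has been decided for any infinite-dimensional separable algebra in this class, including the CAR algebra $\bigotimes_{n\in\NN}M_2$.

The closest earlier work is of two kinds. The first concerns dual modules. For von Neumann algebras the theory goes back to Johnson, Kadison and Ringrose \cite{JKR,KR71}, and an account is given in \cite{SS}. By Haagerup's theorem \cite{Haagerup}, a nuclear $C^*$-algebra has vanishing cohomology in positive degrees with coefficients in any dual module. Thus an $A$-valued cocycle on such an algebra has a primitive with values in $A^{**}$, but the theorem gives no way of bringing that primitive back into $A$.

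The second concerns algebras which are close in the sense of Kadison and Kastler. Christensen, Sinclair, Smith, White and Winter \cite{CSSWW} proved that sufficiently close separable nuclear $C^*$-algebras are isomorphic. There both algebras are self-adjoint, and the isomorphism need not be uniformly close to the identity. Johnson's example \cite{Johnson82} shows that the implementing unitary cannot always be chosen close to $1$. Without separability there may be no isomorphism at all \cite{CC}. For non-self-adjoint perturbations of injective von Neumann algebras see \cite{Roydor}. Recent preprints announce strong Kadison--Kastler stability for all von Neumann algebras \cite{OAIkk} and the failure of spatial conjugacy for close separable $C^*$-algebras \cite{OAIsep}.

\subsection{Main results}

We answer both questions affirmatively.

\begin{theorem}\label{thm:cohomology}
Let $A$ be a simple unital $C^*$-algebra. Then $H^2(A,A)=0$.
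\end{theorem}

\begin{theorem}\label{thm:stability}
Let $A$ be a simple unital $C^*$-algebra. There exist $\varepsilon_0>0$ and $C\ge1$ with the following property. If $m\in C^2(A,A)$ is associative and $\|m-m_0\|\le\varepsilon_0$, then there is a linear bijection $\Phi:A\to A$ such that
\[
\Phi(m(a,b))=\Phi(a)\Phi(b)\quad(a,b\in A),\qquad \|\Phi-\id\|\le C\|m-m_0\|.
\]
\end{theorem}

Separability is not assumed, the cochains need not be completely bounded, and $m$ need not be compatible with any involution. We do not determine $H^n(A,A)$ for $n\ge3$. In particular, Theorem~\ref{thm:stability} is not obtained from the criterion of \cite{Johnson77,RT}. Both theorems follow from a correction result, Theorem~\ref{thm:correction}, for linear maps into an irreducible representation of $A$. It says that a map which nearly satisfies the Leibniz rule modulo $A$ is, modulo $A$, nearly an inner derivation.

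One input needs comment. We use a factorization of matrices over $C^*$-algebras, Proposition~\ref{prop:length}, which by Pisier's work is equivalent to the similarity property. For nuclear algebras this is classical. Thus for UHF algebras, Cuntz algebras, irrational rotation algebras and all other simple unital nuclear $C^*$-algebras, our proofs rely only on long-established results. For arbitrary $A$ we take the similarity property from the recent preprint \cite{OAIsim}, which is used nowhere else.

Finally, Theorem~\ref{thm:example} provides a separable unital AF algebra with only finite-dimensional irreducible representations for which $H^2(A,A)\neq0$.

\subsection{Methods and organization}

Our strategy has parallels in the work of Oliva-Maza and Tomilov \cite{OMT} on renormings of infinite tensor products. They show that the distortions of Hilbertian norms multiply over the factors. They transfer a renorming of the product to a single factor by averaging out the others, without any regularity assumption. Moreover, in one of their examples a perturbation of size $\alpha_n$ contributes $\alpha_n$ to the distortion of a factor, but only $\alpha_n^2$ to its norm.

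We use a similar mechanism to argue by contradiction. Suppose that $A$ is the CAR algebra, acting on an incomplete tensor product $H$ of copies of $\CC^2$, and let $L:A\to\mathcal B(H)$ be a bounded primitive of a cocycle. Imagine that, however many factors are frozen, the remaining ones carry a defect of size $\varepsilon$ which survives every averaging of the distant factors. A unitary $e^{isb}$ detects this defect with a gain of order $s\varepsilon$, at a cost of order $s^2$. Over successive groups of factors the gains add up, which is incompatible with the boundedness of $L$. We turn this outline into a variational principle which needs no tensor decomposition. No theorem of \cite{OMT} is needed in the proofs.

Several ideas are borrowed. Passing to a near maximizer is familiar from Ekeland's principle \cite{Ekeland}. The averaging maps are of the kind used by Hamana \cite{Hamana}, and Lemma~\ref{lem:states}(ii) is a form of excision \cite{AAP}. The use of Pisier's factorization in perturbation theory appears in \cite{CSSW}, and the iteration in Section~\ref{sec:main} is of the type used in \cite{Johnson77,RT}.

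Section~\ref{sec:prelim} collects the external results. The variational principle is proved in Section~\ref{sec:variational}. It gives an estimate on a hereditary subalgebra, which Section~\ref{sec:correction} extends to the whole algebra by simplicity. Section~\ref{sec:main} contains the proofs of the main theorems, and Section~\ref{sec:example} the counterexample.

\medskip
\noindent\textbf{Notation.} We write $\ad_u(a)=[u,a]=ua-au$, $\re x=(x+x^*)/2$ and $\im x=(x-x^*)/(2i)$. For a linear map $L$ between $C^*$-algebras, put $L^\sharp(a)=L(a^*)^*$. Linear maps are applied to matrices entrywise.

In Sections~\ref{sec:prelim}--\ref{sec:main}, $A$ is a simple unital $C^*$-algebra. We fix an irreducible representation, necessarily faithful, and regard $A$ as a subalgebra of $M:=\mathcal B(H)$. For $x\in M$ we set
\[
d(x):=\operatorname{dist}(x,A).
\]

\section{Cochains, words and the Leibniz defect}\label{sec:prelim}

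This section states the known results that we need and introduces two seminorms on $C^1(A,M)$. The first measures how far a map is from being $A$-valued. The second measures how far it is from being a derivation modulo $A$.

\subsection{Consequences of irreducibility}

We use Kadison's transitivity theorem \cite[Section~5.4]{KRbook} in two forms. The unitary group of $A$ acts transitively on the unit sphere of $H$. Also, if $\xi\perp\xi'$, there is a self-adjoint $e\in A$ with $e\xi=0$ and $e\xi'=\xi'$.

If a $C^*$-algebra $A$ of operators has weak closure $R$, then $H^n(A,R)\cong H^n(R,R)$; see \cite{JKR} and \cite[Chapter~3]{SS}. For $n\ge1$ these groups vanish when $R$ is of type I \cite{KR71}. In our situation, therefore,
\begin{equation}\label{eq:JKR}
H^n(A,M)=0,\qquad n\ge1.
\end{equation}

\begin{lemma}\label{lem:open}
There is $c\ge1$ such that, for $n=1,2$ and every $F\in C^n(A,M)$, there exists $G\in C^{n-1}(A,M)$ with
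\[
\|G\|\le c\|F\|,\qquad \|F-\partial G\|\le c\|\partial F\|.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:JKR}, each coboundary operator has closed range. The open mapping theorem gives $F'$ with $\partial F'=\partial F$ and $\|F'\|\le c_1\|\partial F\|$. Then $F-F'$ is a cocycle, so $F-F'=\partial G$ with $\|G\|\le c_2\|F-F'\|$. The constants do not depend on $F$, and $\|\partial F\|\le4\|F\|$.
\end{proof}

\subsection{Factorization of matrices}

A \emph{word of length $n\ge1$} over a unital $C^*$-algebra is a formal product
\[
W=\alpha_0D_1\alpha_1\cdots D_n\alpha_n,
\]
where the $\alpha_j$ are rectangular scalar matrices and the $D_j$ are diagonal matrices over the algebra, of compatible sizes. Its \emph{value} $\val W$ is the resulting matrix, and its \emph{weight} is
\[
|W|:=\prod_{j=0}^n\|\alpha_j\|\prod_{j=1}^n\|D_j\|.
\]
Words of compatible sizes can be concatenated, and $|WW'|\le|W|\,|W'|$.

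A unital $C^*$-algebra has the \emph{similarity property} if each of its bounded unital representations on a Hilbert space is similar to a $*$-representation. Nuclear algebras have this property \cite{Bunce,Christensen}. The main theorem of \cite{OAIsim} states that every unital $C^*$-algebra has it. Pisier \cite{Pisier99,Pisier01} proved that the property is equivalent to the existence of $\ell\in\NN$ and $K_0\ge1$ such that
\begin{equation}\label{eq:length}
\begin{gathered}
\text{every matrix $x$ over the algebra is the value}\\
\text{of a word of length $\ell$ and weight at most $K_0\|x\|$.}
\end{gathered}
\end{equation}
Rectangular matrices are included, by padding with zeros.

\begin{proposition}\label{prop:length}
There exist $\ell$ and $K_0$ such that \eqref{eq:length} holds in $B+\CC1$ for every hereditary $C^*$-subalgebra $B$ of $A$, and in particular in $A$.
\end{proposition}

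\begin{proof}
Otherwise, for each $j$ there is such an algebra $C_j=B_j+\CC1$ in which \eqref{eq:length} fails with $\ell=K_0=j$. Let $C$ be the unitization of the $c_0$-sum of the $C_j$. If $A$ is nuclear, then so is $C$, and $C$ has the similarity property by \cite{Bunce,Christensen}. In general it has this property by \cite{OAIsim}. Hence \eqref{eq:length} holds in $C$ for some $\ell$ and $K_0$. Projecting onto the summands, we see that it holds in every $C_j$ with the same constants. Since a word can be lengthened by inserting identity matrices, this is a contradiction for large $j$.
\end{proof}

We fix $\ell$ and $K_0$ from now on. Note that $d(x^*)=d(x)$. Furthermore, if $R$ is a row and $S$ is a column over $A$, then
\begin{equation}\label{eq:diagonal}
d\bigl(R\operatorname{diag}(y_1,\dots,y_N)S\bigr)\le\|R\|\,\|S\|\max_i d(y_i),\qquad y_1,\dots,y_N\in M,
\end{equation}
as one sees by approximating each $y_i$ separately.

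For $L\in C^1(A,M)$ and a word $W$ over $A$, let
\[
L[W]:=\sum_{j=1}^n\alpha_0D_1\cdots\alpha_{j-1}L(D_j)\alpha_j\cdots D_n\alpha_n
\]
be the expression prescribed by the Leibniz rule. Then
\begin{equation}\label{eq:concat}
L[WW']=L[W]\val W'+(\val W)L[W'].
\end{equation}

\begin{definition}
For $L\in C^1(A,M)$ put
\[
\gamma(L):=\sup_{\|a\|\le1}d(L(a)),\qquad
\theta(L):=\sup_W d\bigl(L(\val W)-L[W]\bigr),
\]
where $W$ runs over the words over $A$ of length at most $3\ell$ and weight at most $1$ whose value is a $1\times1$ matrix.
\end{definition}

\begin{lemma}\label{lem:seminorms}
The functions $\gamma$ and $\theta$ are seminorms, invariant under $L\mapsto L^\sharp$. Moreover:
\begin{enumerate}
\item[(i)] $\theta(L)\le(3\ell+1)\gamma(L)$, and $\gamma(\ad_u)\le2d(u)$ for $u\in M$;
\item[(ii)] for contractions $a_1,a_2,a_3\in A$, we have $d(\partial L(a_1,a_2))\le\theta(L)$ and
\[
d\bigl(L(a_1a_2a_3)-L(a_1)a_2a_3-a_1L(a_2)a_3-a_1a_2L(a_3)\bigr)\le\theta(L);
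\]
\item[(iii)] if $\partial L$ takes values in $A$, then $\theta(L)=0$. In particular, adding $\ad_u$ to a map does not change $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The invariance follows by passing to adjoint words. Assertion (i) follows from \eqref{eq:diagonal}, and (ii) from words of lengths two and three with $1\times1$ factors. In (iii), the map induced by $L$ into the bimodule $M/A$ is a derivation. It therefore obeys the Leibniz rule on each monomial in the expansion of $\val W$.
\end{proof}

\section{Averaging maps and a variational principle}\label{sec:variational}

The result of this section applies to every bounded linear map from $A$ to $M$, and its proof uses only irreducibility. We begin with the objects which replace the freezing and averaging of tensor factors.

Fix a unit vector $\Omega\in H$, and let $\varphi(a)=\langle a\Omega,\Omega\rangle$ for $a\in A$. Let $\mathcal R$ be the set of states of $M$ extending $\varphi$. For self-adjoint $X\in M$ put
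\[
\underline\varphi(X):=\min_{\rho\in\mathcal R}\rho(X).
\]
Let $\mathcal E$ be the set of unital completely positive $A$-bimodule maps $E:M\to M$. It is convex, and compact in the topology of pointwise weak$^*$ convergence. Each $E\in\mathcal E$ is contractive and fixes $A$, so
\begin{equation}\label{eq:E}
d(E(x))\le d(x),\qquad\|E(x)-x\|\le2d(x),\qquad x\in M.
\end{equation}
Finally, consider the convex cone
\[
\mathcal N:=\{h\in A:\ h\ge0,\ h\Omega=0\}.
\]
For $h\in\mathcal N$, let $p_h\in M$ be the spectral projection of $h$ for $[0,1]$. Then
\[
B_h:=A\cap p_hMp_h
\]
is a hereditary $C^*$-subalgebra of $A$.

\begin{lemma}\label{lem:states}
\begin{enumerate}
\item[(i)] For each $\rho\in\mathcal R$ there is $E\in\mathcal E$ such that $\rho(x)=\langle E(x)\Omega,\Omega\rangle$ for all $x\in M$.
\item[(ii)] Let $X\in M$ be self-adjoint and let $\eta>0$. There is $h\in\mathcal N$ such that $\rho(X)\ge\underline\varphi(X)-\eta$ for every state $\rho$ of $M$ with $\rho(h)\le1$.
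\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\pi$ be the GNS representation of $\rho$, with cyclic vector $\Omega_\rho$. The formula $V(a\Omega)=\pi(a)\Omega_\rho$ defines an isometry on $H$ such that $Va=\pi(a)V$ for $a\in A$. Take $E(x)=V^*\pi(x)V$.

(ii) Suppose the contrary. Then the compact sets of states
\[
\{\rho:\ \rho(h)\le1,\ \rho(X)\le\underline\varphi(X)-\eta\},\qquad h\in\mathcal N,
\]
are nonempty. As $\mathcal N$ is closed under sums, they have a common point $\rho$. As $\mathcal N$ is a cone, $\rho$ vanishes on $\mathcal N$. By the Cauchy--Schwarz inequality, $\rho(b)=\rho(b^*)=0$ whenever $b\in A$ and $b\Omega=0$.

Let $a\in A$ satisfy $\varphi(a)=0$. Choose a self-adjoint $e\in A$ with $e\Omega=0$ and $ea\Omega=a\Omega$. Both $(1-e)a$ and $(ea)^*$ annihilate $\Omega$, so $\rho(a)=0$. Hence $\rho\in\mathcal R$, contrary to the definition of $\underline\varphi(X)$.
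\end{proof}

\begin{remark}
Let $A$ be the CAR algebra and let $\Omega$ be a product vector. Suitable projections $p_h$ then freeze the first $n$ tensor factors. If we apply a state to all factors beyond the $n$th and take a generalized limit in $n$, we obtain an element of $\mathcal E$. Thus $\mathcal E$ plays the role of the averages over complementary factors in \cite{OMT}.
\end{remark}

For $L\in C^1(A,M)$, let $\mathcal K(L)$ be the convex hull of the maps
\[
a\longmapsto v^*L(vaw^*)w,\qquad v,w\in A\text{ unitary}.
\]
Every $\Lambda\in\mathcal K(L)$ satisfies $\|\Lambda\|\le\|L\|$ and $\mathcal K(\Lambda)\subseteq\mathcal K(L)$. For self-adjoint $b\in A$ put
\[
D_\Lambda(b):=\re\bigl(\Lambda(b)-b\Lambda(1)\bigr).
\]

\begin{proposition}[Variational principle]\label{prop:variational}
Let $L\in C^1(A,M)$ and $\varepsilon>0$. There exist $\Lambda\in\mathcal K(L)$, $h\in\mathcal N$ and $E\in\mathcal E$ such that
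\[
\|p_hE(D_\Lambda(b))p_h\|\le\varepsilon\|b\|
\]
for all self-adjoint $b\in A$.
\end{proposition}

\begin{proof}
We may assume that $L\ne0$. Put $s=\varepsilon/(4\|L\|)$ and $\eta=s\varepsilon/8$.

\medskip
\noindent\textbf{Step 1: a near maximizer.}
The function
\[
P(\Lambda):=\underline\varphi(\im\Lambda(1))
\]
is bounded on $\mathcal K(L)$. Let $P^*$ be its supremum, choose $\Lambda$ with $P(\Lambda)>P^*-\eta$, and write $X=\im\Lambda(1)$. By Lemma~\ref{lem:states}(ii), there is $h\in\mathcal N$ such that
\begin{equation}\label{eq:persist}
\rho(X)\ge P(\Lambda)-\eta\quad\text{for every state $\rho$ of $M$ with }\rho(h)\le1.
\end{equation}

\medskip
\noindent\textbf{Step 2: a defect which survives every average.}
It suffices to find $E\in\mathcal E$ such that
\[
\langle E(D_\Lambda(b))\zeta,\zeta\rangle\le\varepsilon
\]
for all self-adjoint contractions $b\in A$ and all unit vectors $\zeta\in p_hH$. Indeed, $b$ may be replaced by $-b$, and $E(D_\Lambda(b))$ is self-adjoint.

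Suppose that no such $E$ exists. By compactness, finitely many of these conditions, given by pairs $(b_j,\zeta_j)$, $1\le j\le n$, are already inconsistent. Thus the compact convex set
\[
\Bigl\{\bigl(\langle E(D_\Lambda(b_j))\zeta_j,\zeta_j\rangle\bigr)_{j=1}^n:\ E\in\mathcal E\Bigr\}\subset\RR^n
\]
is disjoint from $(-\infty,\varepsilon]^n$. Separating the two sets, we find $\lambda_j\ge0$ with $\sum_j\lambda_j=1$ such that
\begin{equation}\label{eq:witness}
\sum_{j=1}^n\lambda_j\langle E(D_\Lambda(b_j))\zeta_j,\zeta_j\rangle\ge\varepsilon\qquad\text{for every }E\in\mathcal E.
\end{equation}

\medskip
\noindent\textbf{Step 3: a first-order gain at a second-order cost.}
Choose unitaries $w_j\in A$ with $w_j\Omega=\zeta_j$. Put $v_j=e^{isb_j}w_j$ and
\[
\Lambda'(a):=\sum_{j=1}^n\lambda_jv_j^*\Lambda(v_jaw_j^*)w_j,\qquad a\in A.
\]
Then $\Lambda'\in\mathcal K(L)$, and
\[
\Lambda'(1)=\sum_{j=1}^n\lambda_jw_j^*f_j(s)w_j,\qquad f_j(t):=e^{-itb_j}\Lambda(e^{itb_j}).
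\]
We have $f_j'(0)=i(\Lambda(b_j)-b_j\Lambda(1))$ and $\|f_j''(t)\|\le4\|L\|$. Taylor's formula therefore gives
\[
\im f_j(s)\ge X+sD_\Lambda(b_j)-2s^2\|L\|\,1.
\]

Let $\rho\in\mathcal R$, and let $E$ correspond to $\rho$ as in Lemma~\ref{lem:states}(i). The state $\rho_j=\rho(w_j^*\,\cdot\,w_j)$ satisfies
\[
\rho_j(x)=\langle E(x)\zeta_j,\zeta_j\rangle,\qquad x\in M.
\]
In particular, $\rho_j(h)=\langle h\zeta_j,\zeta_j\rangle\le1$. By \eqref{eq:persist} and \eqref{eq:witness},
\[
\rho(\im\Lambda'(1))\ge P(\Lambda)-\eta+s\varepsilon-2s^2\|L\|=P(\Lambda)+3\eta.
\]
Since $\rho\in\mathcal R$ was arbitrary, $P(\Lambda')\ge P(\Lambda)+3\eta>P^*$. This contradiction completes the proof.
\end{proof}

\section{From a hereditary subalgebra to the whole algebra}\label{sec:correction}

We now use simplicity to globalize estimates obtained under the projection $p_h$. The constants must not depend on $h$, and this is where Proposition~\ref{prop:length} enters.

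\begin{lemma}\label{lem:column}
For each $h\in\mathcal N$ there is a finite column $x$ with entries in $B_hA$ such that $x^*x=1$.
\end{lemma}

\begin{proof}
The element $e=(1-h)_+$ lies in $B_h$, and it is nonzero since $e\Omega=\Omega$. As $A$ is simple and unital, $1=\sum_i a_ie^2b_i$ for finitely many $a_i,b_i\in A$. Hence
\[
2\cdot1\le\sum_i(a_ie^2a_i^*+b_i^*e^2b_i).
\]
Thus some finite sum $g=\sum_i y_i^*e^2y_i$ is invertible. Take $x_i=ey_ig^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop:spread}
Let $L\in C^1(A,M)$, $h\in\mathcal N$ and $\kappa\ge0$. Assume that $d(rL(a)r')\le\kappa$ for all contractions $r,r'\in B_h$ and $a\in A$. Then there is $u\in M$ such that
\[
\gamma(L-\ad_u)\le\ell K_0\kappa+3K_0^3\theta(L).
\]
\end{proposition}

\begin{proof}
Write $\theta=\theta(L)$, and let $x$ be as in Lemma~\ref{lem:column}. Choose words $V$ and $V'$ over $A$, of length $\ell$ and weight at most $K_0$, with values $x$ and $x^*$ respectively. Set
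\[
u:=L[V']x.
\]
The word $V'V$ has value $1$, and $d(L(1))=d(\partial L(1,1))\le\theta$. Hence \eqref{eq:concat} gives
\begin{equation}\label{eq:u}
d(u+x^*L[V])\le(K_0^2+1)\theta.
\end{equation}

Let $a\in A$ be a contraction. The matrix $xax^*$ is a contraction with entries in $B_h$. It is thus the value of a word $W=\alpha_0D_1\cdots D_\ell\alpha_\ell$ over $B_h+\CC1$ of weight at most $K_0$. The word $V'WV$ has length $3\ell$ and value $a$, and
\[
L[V'WV]=ua+x^*L[W]x+ax^*L[V].
\]
Combining the definition of $\theta$ with \eqref{eq:u}, we obtain
\begin{equation}\label{eq:spread}
d(L(a)-[u,a])\le(K_0^3+K_0^2+1)\theta+d(x^*L[W]x).
\end{equation}

The element $x^*L[W]x$ is a sum of $\ell$ terms $RL(D_j)S$ with $\|R\|\,\|D_j\|\,\|S\|\le K_0$. The row $R$ has entries in the span of $AB_h$, and the column $S$ has entries in the span of $B_hA$. Let $(e_\iota)$ be a contractive approximate unit of $B_h$. Then $Re_\iota\to R$ and $e_\iota S\to S$. By assumption, the diagonal entries of $e_\iota L(D_j)e_\iota$ are within $\kappa\|D_j\|$ of $A$. Hence \eqref{eq:diagonal} yields $d(RL(D_j)S)\le K_0\kappa$, and the claim follows from \eqref{eq:spread}.
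\end{proof}

The next estimate is a quantitative form of Sakai's theorem. It will control the norms of the correcting operators and allow us to pass to a limit.

\begin{proposition}\label{prop:sakai}
For every $u\in M$,
\[
d(u)\le2(\ell K_0+2)\gamma(\ad_u).
\]
\end{proposition}

\begin{proof}
Since $\gamma(\ad_{u^*})=\gamma(\ad_u)$, it suffices to prove the estimate without the initial factor $2$ for self-adjoint $u$. Write $\gamma=\gamma(\ad_u)$.

Let $E\in\mathcal E$ and $y=E(u)-u$. For every unitary $w\in A$, \eqref{eq:E} gives
\[
\|w^*yw-y\|=\|E([u,w])-[u,w]\|\le2\gamma.
\]
By transitivity, the closed numerical range of $y$ is an interval of length at most $2\gamma$. This interval contains $0$. Indeed, the spectrum of $E(u)$ lies in the convex hull of the spectrum of $u$, so neither $y\ge t1$ nor $y\le-t1$ can hold with $t>0$. Consequently, $\|y\|\le2\gamma$.

Put $\mu=\langle u\Omega,\Omega\rangle$. By Lemma~\ref{lem:states}(i), we have $|\rho(u)-\mu|\le2\gamma$ for all $\rho\in\mathcal R$. Given $\eta>0$, apply Lemma~\ref{lem:states}(ii) to $u$ and to $-u$, and let $h$ be the sum of the two resulting elements of $\mathcal N$. Testing on unit vectors in $p_hH$, we get
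\[
\|p_h(u-\mu1)p_h\|\le2\gamma+\eta.
\]
If $x=(x_i)$ is the column from Lemma~\ref{lem:column}, then $p_hx_i=x_i$, and hence
\[
\Bigl\|\sum_i x_i^*ux_i-\mu1\Bigr\|\le2\gamma+\eta.
\]
On the other hand, let $V$ be a word of length $\ell$ and weight at most $K_0$ with value $x$. Then
\[
\sum_i x_i^*ux_i-u=x^*\ad_u[V],
\]
and by \eqref{eq:diagonal} this element is within $\ell K_0\gamma$ of $A$. Therefore $d(u)\le(\ell K_0+2)\gamma+\eta$. Let $\eta\to0$.
\end{proof}

We can now prove the result from which both main theorems will follow.

\begin{theorem}\label{thm:correction}
There is $K\ge1$ such that, for every $L\in C^1(A,M)$, there exists $u\in M$ with
\[
\|u\|\le K\gamma(L),\qquad\gamma(L-\ad_u)\le K\theta(L).
\]
\end{theorem}

\begin{proof}
Write $\theta=\theta(L)$. The constants $K_1,K_2$ below depend only on $c$, $\ell$ and $K_0$.

\medskip
\noindent\textbf{Step 1: correction on a hereditary subalgebra.}
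Assume first that $L=L^\sharp$. Fix $\varepsilon>0$, and let $\Lambda$, $h$ and $E$ be given by Proposition~\ref{prop:variational}.

Let $b\in A$ be a self-adjoint contraction. For unitaries $v,w\in A$, Lemma~\ref{lem:seminorms}(ii) gives
\begin{align*}
d\bigl(v^*L(vbw^*)w-v^*L(v)b-L(b)-bL(w^*)w\bigr)&\le\theta,\\
d\bigl(v^*L(vw^*)w-v^*L(v)-L(w^*)w\bigr)&\le\theta.
\end{align*}
Multiply the second expression by $b$ on the left, subtract it from the first, and take the convex combination which defines $\Lambda$. We obtain
\[
d\bigl(\Lambda(b)-b\Lambda(1)-L(b)-[Y,b]\bigr)\le2\theta,
\]
where $Y$ is a convex combination of elements $v^*L(v)$ and does not depend on $b$. Put $y=(Y-Y^*)/2$. Then $\re[Y,b]=[y,b]$, while $L(b)$ is self-adjoint. Taking real parts and applying $E$, we get
\begin{equation}\label{eq:first}
d\bigl(E(D_\Lambda(b))-E(L(b))-[E(y),b]\bigr)\le2\theta.
\end{equation}

Since $E$ is a bimodule map,
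\[
\partial(E\circ L-L)=(E-\id)\circ\partial L.
\]
This cochain has norm at most $2\theta$, by \eqref{eq:E} and Lemma~\ref{lem:seminorms}(ii). Lemma~\ref{lem:open} therefore provides $y'\in M$ with
\[
\|E\circ L-L-\ad_{y'}\|\le2c\theta.
\]
Set $L_1=L+\ad_{y'+E(y)}$. Then $\theta(L_1)=\theta$, and \eqref{eq:first} yields
\[
d\bigl(L_1(b)-E(D_\Lambda(b))\bigr)\le(2+2c)\theta.
\]
For contractions $r,r'\in B_h$ we have $\|rE(D_\Lambda(b))r'\|\le\varepsilon$. Splitting a contraction $a\in A$ into its real and imaginary parts, we conclude that
\[
d(rL_1(a)r')\le(4+4c)\theta+2\varepsilon.
\]

\medskip
\noindent\textbf{Step 2: approximate correction on $A$.}
Apply Proposition~\ref{prop:spread} to $L_1$. A general $L$ can be written as $L'+iL''$, where
\[
L'=\frac{L+L^\sharp}{2},\qquad L''=\frac{L-L^\sharp}{2i}
\]
are fixed by $\sharp$ and satisfy $\theta(L'),\theta(L'')\le\theta$. Adding the two corrections, we find, for every $L$ and every $\varepsilon>0$, an operator $u_\varepsilon\in M$ with
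\begin{equation}\label{eq:approx}
\gamma(L-\ad_{u_\varepsilon})\le K_1(\theta+\varepsilon).
\end{equation}

\medskip
\noindent\textbf{Step 3: removal of the error.}
If $\theta>0$, take $u=u_\varepsilon$ with $\varepsilon=\theta$. If $\theta=0$, then \eqref{eq:approx} and Proposition~\ref{prop:sakai} show that the classes of $u_{1/n}$ form a Cauchy sequence in $M/A$. Let $u$ represent the limit. By Lemma~\ref{lem:seminorms}(i), we then have $\gamma(L-\ad_u)=0$. In both cases,
\[
\gamma(L-\ad_u)\le2K_1\theta.
\]
It follows that $\gamma(\ad_u)\le\gamma(L)+2K_1\theta$. By Lemma~\ref{lem:seminorms}(i) and Proposition~\ref{prop:sakai}, $d(u)\le K_2\gamma(L)$. Subtracting an element of $A$ from $u$ does not change $\gamma(L-\ad_u)$, so we may arrange that $\|u\|\le2K_2\gamma(L)$.
\end{proof}

\section{Vanishing of cohomology and stability of the product}\label{sec:main}

Both main theorems are proved by first solving the problem with values in $M$, and then using Theorem~\ref{thm:correction} to move the solution into $A$. The linear problem needs one correction, and the nonlinear problem a convergent sequence of them.

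\subsection{The linear problem}

\begin{proof}[Proof of Theorem~\ref{thm:cohomology}]
Let $\omega\in C^2(A,A)$ be a cocycle. By \eqref{eq:JKR}, we have $\omega=\partial L$ for some $L\in C^1(A,M)$. Lemma~\ref{lem:seminorms}(iii) gives $\theta(L)=0$. By Theorem~\ref{thm:correction}, there is $u\in M$ such that $\psi=L-\ad_u$ takes values in $A$. Since $\partial\psi=\omega$, the proof is complete.
\end{proof}

\subsection{The nonlinear problem}

In what follows, $\id$ also denotes the inclusion of $A$ in $M$. The next lemma supplies the quadratic estimate which makes the iteration converge.

\begin{lemma}\label{lem:quadratic}
There is $K'\ge1$ with the following property. If $L\in C^1(A,M)$, $\|L\|\le1/6$, and the range of $\Theta=\id+L$ is a subalgebra of $M$, then
\[
\theta(L)\le K'\|L\|\gamma(L).
\]
\end{lemma}

\begin{proof}
Put $\lambda=\|L\|$ and $\gamma=\gamma(L)$, so that $\gamma\le\lambda$.

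For $a\in A$, write $L(a)=a_1+e$ with $a_1\in A$ and $\|e\|\le2\gamma\|a\|$. Then $a=\Theta(a)-e-a_1$, and $\|a_1\|\le3\lambda\|a\|\le\|a\|/2$. Repeat this with $-a_1$ in place of $a$, and continue in the same way. Summing the resulting series, we find $\widetilde a\in\Theta(A)$ with
\begin{equation}\label{eq:tilde}
\|\widetilde a-a\|\le4\gamma\|a\|.
\end{equation}

Next, let $y=\Theta(a')$ with $a'\in A$, and let $a\in A$. Then $y-L(a)=a'+L(a'-a)$, and $\|a'-a\|\le2\|y-\Theta(a)\|$. Hence
\begin{equation}\label{eq:range}
d(y-L(a))\le2\gamma\bigl(\|y-a\|+\lambda\|a\|\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:tilde2}
d(\widetilde a-a-L(a))\le10\lambda\gamma\|a\|.
\end{equation}

Now let $W=\alpha_0D_1\cdots D_n\alpha_n$ be a word occurring in the definition of $\theta$, with value $a$. After rescaling, we may assume that all its factors are contractions. Apply \eqref{eq:tilde} to the diagonal entries of $D_j$ to obtain a diagonal matrix $D_j+\Delta_j$ over $\Theta(A)$, with $\|\Delta_j\|\le4\gamma\le1$. Since $\Theta(A)$ is an algebra,
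\[
y:=\alpha_0(D_1+\Delta_1)\alpha_1\cdots(D_n+\Delta_n)\alpha_n\in\Theta(A).
\]
Expand the product as $y=a+y_1+y_2$, where $y_1$ collects the terms containing exactly one $\Delta_j$. Then
\[
\|y-a\|\le2^{n+2}\gamma,\qquad\|y_2\|\le2^{n+4}\gamma^2,\qquad d(y_1-L[W])\le10n\lambda\gamma,
\]
the last estimate being a consequence of \eqref{eq:diagonal} and \eqref{eq:tilde2}. Together with \eqref{eq:range}, these give
\[
d(L(a)-L[W])\le(2^{n+3}+2+2^{n+4}+10n)\lambda\gamma.
\]
As $n\le3\ell$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Enlarge the constant $K$ of Theorem~\ref{thm:correction} so that $K\ge K'$, and put
\[
\lambda_0=\frac1{18K^2},\qquad
\varepsilon_0=\min\Bigl\{\frac1{24c^2},\frac{\lambda_0}{14Kc}\Bigr\}.
\]
Let $m$ be associative, with $\varepsilon:=\|m-m_0\|\le\varepsilon_0$.

\medskip
\noindent\textbf{Step 1: a representation of $(A,m)$ on $H$.}
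For a map $\Theta=\id+L$ from $A$ to $M$, define its multiplicative defect by
\[
\beta(a,b):=\Theta(a)\Theta(b)-\Theta(m(a,b)).
\]
The associativity of $m$ gives
\[
\Theta(a_1)\beta(a_2,a_3)-\beta(m(a_1,a_2),a_3)+\beta(a_1,m(a_2,a_3))-\beta(a_1,a_2)\Theta(a_3)=0.
\]
Hence $\|\partial\beta\|\le2(\|L\|+\varepsilon)\|\beta\|$. Let $G$ be given by Lemma~\ref{lem:open} with $F=\beta$. The defect $\beta'$ of $\Theta-G$ is
\[
\beta'(a,b)=(\beta-\partial G)(a,b)-L(a)G(b)-G(a)L(b)+G(m(a,b)-ab)+G(a)G(b).
\]
Therefore
\[
\|\beta'\|\le\bigl(4c\|L\|+3c\varepsilon+c^2\|\beta\|\bigr)\|\beta\|.
\]
If $\|L\|\le2c\varepsilon$ and $\|\beta\|\le\varepsilon$, it follows that $\|\beta'\|\le12c^2\varepsilon\|\beta\|\le\|\beta\|/2$.

Start with $L=0$, for which $\|\beta\|=\varepsilon$, and iterate. After $j$ corrections the defect is at most $2^{-j}\varepsilon$, and the norms of the corrections sum to at most $2c\varepsilon$. In the limit we obtain a homomorphism
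\[
\Theta_0=\id+L_0:(A,m)\to M,\qquad\|L_0\|\le2c\varepsilon.
\]

\medskip
\noindent\textbf{Step 2: improvement by a similarity.}
Let $\Theta=\id+L:(A,m)\to M$ be a homomorphism with $\lambda:=\|L\|\le\lambda_0$, and write $\gamma=\gamma(L)$. By Theorem~\ref{thm:correction} and Lemma~\ref{lem:quadratic}, there is $u\in M$ with
\[
\|u\|\le K\gamma\le\tfrac12,\qquad\gamma(L-\ad_u)\le K^2\lambda\gamma.
\]
Then $e^{-u}\Theta(\cdot)e^u=\id+\widehat L$ is again a homomorphism. For $z\in M$, the exponential series gives
\[
\|e^{-u}ze^u-z\|\le4\|u\|\,\|z\|,\qquad
\|e^{-u}ze^u-z+[u,z]\|\le4\|u\|^2\|z\|.
\]
Hence
\[
\|\widehat L-L+\ad_u\|\le4\|u\|^2+4\|u\|\lambda\le8K^2\lambda\gamma.
\]
Consequently,
\begin{equation}\label{eq:halve}
\gamma(\widehat L)\le9K^2\lambda\gamma\le\frac\gamma2,\qquad\|\widehat L-L\|\le3K\gamma.
\end{equation}

\medskip
\noindent\textbf{Step 3: passage to the limit.}
Apply Step 2 repeatedly, starting from $\Theta_0$. By induction and \eqref{eq:halve}, the homomorphisms $\id+L_j$ so obtained satisfy
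\[
\gamma(L_j)\le2^{1-j}c\varepsilon,\qquad
\|L_j\|\le2c\varepsilon+12Kc\varepsilon\le14Kc\varepsilon\le\lambda_0.
\]
Thus the construction continues indefinitely, and the maps $\id+L_j$ converge in norm to a homomorphism $\Phi:(A,m)\to M$. Since $\gamma(L_j)\to0$, the range of $\Phi$ lies in $A$. Finally, $\|\Phi-\id\|\le14Kc\varepsilon<1$, so $\Phi$ is a bijection of $A$.
\end{proof}

\section{The role of simplicity}\label{sec:example}

We conclude by showing that Theorem~\ref{thm:cohomology} does not extend to all unital AF algebras. The example is an additive version of the multiplication of distortions in \cite{OMT}. Each of $N$ tensor factors contributes a fixed amount to the norm of every primitive, whereas the cocycle itself has norm $O(N/\log N)$. The saving comes from the Hilbert matrix, as in the lower bound for triangular truncation in \cite{KP}.

\begin{theorem}\label{thm:example}
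There is a separable unital AF algebra $A$, all of whose irreducible representations are finite-dimensional, such that $H^2(A,A)\ne0$.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1: the building blocks.}
Fix $N\ge2$. For $1\le j\le N$ let $F_j=M_2^{\otimes j}\otimes1\subseteq M_2^{\otimes N}$, and let $F_j=F_N$ for $j>N$. Denote by $X_j$ and $Z_j$ the matrices
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
acting in the $j$th factor. For $1\le j\le N+1$ and $s\in\NN^{j-1}$, let $\chi_s$ be the characteristic function of the set of $t\in\NN^N$ beginning with $s$. Define
\[
A_N:=\overline{\operatorname{span}}\{\chi_sa:\ 1\le j\le N+1,\ s\in\NN^{j-1},\ a\in F_j\}\subset\ell^\infty(\NN^N,F_N).
\]
Any finite collection of the spaces $\chi_sF_j$ spans a finite-dimensional $*$-algebra. Hence $A_N$ is a separable unital AF algebra. Its irreducible representations have dimension at most $2^N$.

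The following property holds for the generators, and hence for every $f\in A_N$:
\begin{enumerate}
\item[$(*)$] if $j\le N$ and $t_1,\dots,t_{j-1}$ are fixed, then $f(t)$ converges to an element of $F_j$ as $t_j\to\infty$, uniformly in $t_{j+1},\dots,t_N$.
\end{enumerate}

\medskip
\noindent\textbf{Step 2: a small cocycle.}
Put $\epsilon_j(t)=(-1)^{t_j}$ and $\phi=\sum_{j=1}^N\epsilon_jZ_j$. For $1\le i\le2N$ and $1\le j\le N$, let
\[
\sigma_j:=\sum_{k=j}^{2N}\frac1{k-j+\frac12}\ge\log N,\qquad
c_{ij}:=\frac1{\sigma_j(i-j+\frac12)},\qquad
h_i:=\sum_{j=1}^Nc_{ij}\epsilon_jZ_j.
\]
Thus $\sum_{i\ge j}c_{ij}=1$ for each $j$. Let $E_i$ be the trace-preserving conditional expectation onto $F_i$, applied pointwise, and define
\[
L(f):=\sum_{i=1}^{2N}[h_i,E_i(f)],\qquad f\in A_N.
\]

The matrix $\bigl((i-j+\frac12)^{-1}\bigr)_{i,j\in\mathbb Z}$ has norm $\pi$ on $\ell^2(\mathbb Z)$. The elements $\epsilon_jZ_j$ are diagonal with entries $\pm1$, so
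\[
\sum_{i=1}^{2N}h_i^2\le\frac{\pi^2N}{(\log N)^2}\,1.
\]
The Cauchy--Schwarz inequality for rows and columns now gives
\[
\|L\|\le2\sqrt{2N}\,\frac{\pi\sqrt N}{\log N}\le\frac{9N}{\log N}.
\]

We claim that $\psi=L-\ad_\phi$ maps $A_N$ into itself. For $s\in\NN^{j-1}$ and $a\in F_j$,
\[
\psi(\chi_sa)=\chi_s\sum_{k=1}^N\epsilon_k\Bigl(\sum_{i=1}^{2N}c_{ik}[Z_k,E_i(a)]-[Z_k,a]\Bigr).
\]
The terms with $k>j$ vanish. So does the term with $k=j$, because $[Z_j,E_i(a)]$ is zero for $i<j$ and equals $[Z_j,a]$ for $i\ge j$. For $k<j$, the sign $\epsilon_k$ is constant on the support of $\chi_s$, and the expression in parentheses lies in $F_j$. This proves the claim. Hence
\[
\omega_N:=\partial L=\partial\psi
\]
is an $A_N$-valued cocycle with $\|\omega_N\|\le27N/\log N$.

\medskip
\noindent\textbf{Step 3: every primitive is large.}
Let $\psi'\in C^1(A_N,A_N)$ satisfy $\partial\psi'=\omega_N$. Then $D=\psi-\psi'$ is a derivation of $A_N$. It annihilates the central projections $\chi_t$, $t\in\NN^N$, and so induces derivations $D_t$ of $F_N$ with $D(f)(t)=D_t(f(t))$. Put
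\[
\Delta_t:=\ad_{\phi(t)}+D_t.
\]
Since $\ad_\phi+D=L-\psi'$, we have $\|\Delta_t\|\le\|L\|+\|\psi'\|$.

Let $v=X_1\cdots X_N$ and $w_j=X_{j+1}\cdots X_N$. By the Leibniz rule,
\begin{equation}\label{eq:sum}
v^*\Delta_t(v)=\sum_{j=1}^Nw_j\bigl(-2\epsilon_j(t)Z_j+X_jD_t(X_j)\bigr)w_j.
\end{equation}
We choose $t$ and a product $\xi=\xi_1\otimes\dots\otimes\xi_N$ of standard basis vectors one coordinate at a time. Suppose that the coordinates before the $j$th have been chosen, and put $s=(t_1,\dots,t_{j-1})$. By $(*)$ applied to $D(\chi_sX_j)$, the matrix $X_jD_t(X_j)$ converges to some $g_j\in F_j$ as $t_j\to\infty$, uniformly in the later coordinates.

Since $X_j^2=1$, we have $X_jg_jX_j=-g_j$. The number $\langle g_j\xi,\xi\rangle$ depends only on $\xi_1,\dots,\xi_j$, and it changes sign when $\xi_j$ is flipped. Choose $\xi_j$ so that its real part is nonnegative. Then choose $t_j$ so large that $\|X_jD_t(X_j)-g_j\|\le1$ for all later coordinates, and of such parity that $-\epsilon_j(t)\langle Z_j\xi,\xi\rangle=1$.

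The unitary $w_j$ commutes with $Z_j$ and $g_j$. Therefore each term of \eqref{eq:sum} contributes at least $1$ to $\re\langle v^*\Delta_t(v)\xi,\xi\rangle$. Thus $\|\Delta_t\|\ge N$, and
\begin{equation}\label{eq:large}
\|\psi'\|\ge N-\frac{9N}{\log N}.
\end{equation}

\medskip
\noindent\textbf{Step 4: the direct sum.}
Let $A$ be the unitization of the $c_0$-sum of the algebras $A_N$, $N\ge2$, regarded as a subalgebra of their product. It is a separable AF algebra with only finite-dimensional irreducible representations. Since $L(1)=0$, the cocycle $\omega_N$ vanishes when either argument is $1$. Hence
\[
\omega(a,b):=\Bigl(\frac{\log N}{N}\,\omega_N(a_N,b_N)\Bigr)_{N\ge2}
\]
defines a bounded cocycle with values in $A$. Suppose that $\omega=\partial\Psi$ with $\Psi\in C^1(A,A)$. Restricting $\Psi$ to $A_N$ and projecting onto $A_N$, we obtain a primitive of $N^{-1}(\log N)\omega_N$. By \eqref{eq:large}, $\|\Psi\|\ge\log N-9$ for every $N$, which is impossible.
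\end{proof}

\begin{thebibliography}{99}

\bibitem{AAP} C.~A. Akemann, J. Anderson and G.~K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

\bibitem{Bunce} J.~W. Bunce, \emph{The similarity problem for representations of $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{81} (1981), 409--414.

\bibitem{CC} M.-D. Choi and E. Christensen, \emph{Completely order isomorphic and close $C^*$-algebras need not be $*$-isomorphic}, Bull. London Math. Soc. \textbf{15} (1983), 604--610.

\bibitem{Christensen} E. Christensen, \emph{On non self-adjoint representations of $C^*$-algebras}, Amer. J. Math. \textbf{103} (1981), 817--833.

\bibitem{CSSW} E. Christensen, A.~M. Sinclair, R.~R. Smith and S. White, \emph{Perturbations of $C^*$-algebraic invariants}, Geom. Funct. Anal. \textbf{20} (2010), 368--397.

\bibitem{CSSWW} E. Christensen, A.~M. Sinclair, R.~R. Smith, S. White and W. Winter, \emph{Perturbations of nuclear $C^*$-algebras}, Acta Math. \textbf{208} (2012), 93--150.

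\bibitem{Ekeland} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{Haagerup} U. Haagerup, \emph{All nuclear $C^*$-algebras are amenable}, Invent. Math. \textbf{74} (1983), 305--319.

\bibitem{Hamana} M. Hamana, \emph{Injective envelopes of $C^*$-algebras}, J. Math. Soc. Japan \textbf{31} (1979), 181--197.

\bibitem{Johnson77} B.~E. Johnson, \emph{Perturbations of Banach algebras}, Proc. London Math. Soc. (3) \textbf{34} (1977), 439--458.

\bibitem{Johnson82} B.~E. Johnson, \emph{A counterexample in the perturbation theory of $C^*$-algebras}, Canad. Math. Bull. \textbf{25} (1982), 311--316.

\bibitem{JKR} B.~E. Johnson, R.~V. Kadison and J.~R. Ringrose, \emph{Cohomology of operator algebras. III. Reduction to normal cohomology}, Bull. Soc. Math. France \textbf{100} (1972), 73--96.

\bibitem{KR71} R.~V. Kadison and J.~R. Ringrose, \emph{Cohomology of operator algebras. I. Type I von Neumann algebras}, Acta Math. \textbf{126} (1971), 227--243.

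\bibitem{KRbook} R.~V. Kadison and J.~R. Ringrose, \emph{Fundamentals of the Theory of Operator Algebras}, Vol.~I, Academic Press, 1983.

\bibitem{KP} S. Kwapie\'n and A. Pe\l czy\'nski, \emph{The main triangle projection in matrix spaces and its applications}, Studia Math. \textbf{34} (1970), 43--68.

\bibitem{OMT} J. Oliva-Maza and Y. Tomilov, \emph{On similarity to contraction semigroups and tensor products, II: Infinite tensor products}, arXiv preprint, June 2026.

\bibitem{OAIsim} OpenAI, \emph{Kadison's similarity theorem through uniform derivation estimates}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAIkk} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAIsep} OpenAI, \emph{Close separable $C^*$-algebras without spatial conjugacy}, preprint, October 2026, \url{https://github.com/openai/math}.

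\bibitem{Pisier99} G. Pisier, \emph{The similarity degree of an operator algebra}, St. Petersburg Math. J. \textbf{10} (1999), 103--146.

\bibitem{Pisier01} G. Pisier, \emph{Similarity problems and length}, Taiwanese J. Math. \textbf{5} (2001), 1--17.

\bibitem{RT} I. Raeburn and J.~L. Taylor, \emph{Hochschild cohomology and perturbations of Banach algebras}, J. Funct. Anal. \textbf{25} (1977), 258--266.

\bibitem{Roydor} J. Roydor, \emph{Dual operator algebras close to injective von Neumann algebras}, arXiv:1104.0517.

\bibitem{Sakai} S. Sakai, \emph{Derivations of simple $C^*$-algebras}, J. Funct. Anal. \textbf{2} (1968), 202--206.

\bibitem{SS} A.~M. Sinclair and R.~R. Smith, \emph{Hochschild Cohomology of von Neumann Algebras}, London Math. Soc. Lecture Note Ser. \textbf{203}, Cambridge University Press, 1995.

\end{thebibliography}

\end{document}
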